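\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsthm,amssymb}
\newtheorem{thrm}{Theorem}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\b}{\beta}
\renewcommand{\phi}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}

\begin{document}

\title[Random matrix statistics and the mean spacing]{Random Matrix Statistics Are Decided\\ at the Scale of the Mean Spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider sequences of finite or infinite particle systems on the line with general pair interactions. Under mild regularity conditions, the local statistics are those of the $\b$-ensembles if and only if the interaction tends to $|t|^\b$ on the scale of the mean spacing. At larger distances it may be screened, attractive or oscillating. In particular, a short-range gas with repulsion exponent $\b$ has random matrix statistics at high density. If the limiting interaction is a power only at infinity, we obtain new universal limits and show that there is no phase transition. No convexity is assumed.
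\end{abstract}

\maketitle

\section{Introduction and Main Results}

The bulk statistics of large random matrices are observed in many systems with no matrix behind them. A natural class of models for this phenomenon consists of the densities on $\R^N$ proportional to
\begin{align}\label{ens}
\prod_{i<j}\phi(x_i-x_j)\,e^{-N\sum_jQ(x_j)} .
\end{align}
For $\phi(t)=|t|^\b$ these are the $\b$-ensembles. Their bulk limit is the point process $\Sine_\b$, which we normalize to have density one. It was constructed for quadratic $Q$ by Valk\'o and Vir\'ag \cite{VV} and is the same for a large class of potentials \cite{BEY,Shc,BFG}.

G\"otze and Venker \cite{GV} conjectured that the bulk statistics of \eqref{ens} depend only on the order $\b$ of the zero of $\phi$ at the origin, the \emph{repulsion exponent}. They treated $\b=2$, and Venker \cite{Ven} treated all $\b>0$. Both papers take $\phi(t)=|t|^\b e^{-h(t)}$ with an analytic Schwartz function $h$, and an analytic $Q$ which is sufficiently convex in terms of $h$. Their motivation was to explain the spacings between parked cars, perching birds or arriving buses. In \eqref{ens}, however, the interaction departs from a power only at distances of order $N$ spacings. A gas with short-range forces is not of this kind. In this paper we determine which part of an interaction matters.

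An \emph{interaction} is a continuous even function $\phi\ge0$ which is positive away from $0$. We write $U=-\log\phi$, and $X(J)$ for the number of points of a configuration $X$ in $J$. A point process $X$ is a \emph{Gibbs process} for $\phi$ and an external field $Q$ if, for every $J=[-A,A]$, given $X\setminus J$ and $X(J)$, the points in $J$ have density proportional to
\begin{align}\label{DLR}
\prod_{i<j}\phi(x_i-x_j)\prod_i\omega(x_i),\qquad
\omega(x)=e^{-Q(x)}\lim_{B\to\infty}\prod_{y\in X\setminus J,\ |y|\le B}\frac{\phi(x-y)}{\phi(y)} .
\end{align}
The product is required to converge almost surely, uniformly on $J$, to a function positive in the interior. If no field is mentioned, $Q=0$. Finite ensembles such as \eqref{ens} are included.

A configuration has \emph{density} $\rho$ if $X([0,B])/B$ and $X([-B,0])/B$ tend to $\rho$. We write $\Sine_\b(\rho)$ for $\Sine_\b$ dilated to density $\rho$; for $\rho=0$ this is the empty process. Convergence of point processes is in law, for the vague topology.

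Let $X_N$ be Gibbs processes for interactions $\phi_N=e^{-U_N}$ and fields $Q_N\in C^2$, written in units in which spacings are of order one. We assume:
\begin{enumerate}
\item[(H1)] The intensity measures are at most $C\,dx$, and $Q_N''\to0$ locally uniformly.
\item[(H2)] $\phi_N$ converges locally uniformly to an interaction $\phi$.
\item[(H3)] $U_N$ is locally absolutely continuous on $[1,\infty)$, and
\[
\lim_{B\to\infty}\limsup_{N\to\infty}\sup_{0\le\tau\le1}\int_B^\infty|U_N'(t+\tau)-U_N'(t)|\,dt=0 .
\]
\end{enumerate}
By (H1) the sequence $(X_N)$ is tight.

\begin{thrm}\label{crit}
Assume \textup{(H1)--(H3)} and let $\b>0$.
\begin{enumerate}
\item[(a)] If $\phi(t)=c|t|^\b$, then every limit point of $(X_N)$ is a mixture of the processes $\Sine_\b(\rho)$, $\rho\ge0$.
\item[(b)] If some limit point is such a mixture and is not almost surely empty, then $\phi(t)=c|t|^\b$.
\end{enumerate}
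\end{thrm}

\begin{remark*}\noindent
\begin{itemize}
\item (H3) holds if $|U_N''(t)|\le Ct^{-2}$. Thus (a) applies to
\[
\phi_N(t)=|t|^\b\exp\{-h_1(t/\ell_{N,1})-\dots-h_k(t/\ell_{N,k})\}
\]
for even Schwartz functions $h_j$ of any sign and size, and ranges $\ell_{N,j}$ tending to infinity arbitrarily slowly. It is enough that each $h_j$ is absolutely continuous with $h_j'\in L^1$. Fully screened interactions, which are constant for $|t|\ge\ell_N$, are also covered.
\item No equilibrium measure, rigidity or stationarity is assumed, and there is no average over the point of observation.
\item The mixture expresses only that the local density may be random. If $X_N([0,B])/B\to1$ in probability as $N\to\infty$ and then $B\to\infty$, the theorem says that $X_N\to\Sine_\b$ if and only if $\phi(t)=c|t|^\b$.
\end{itemize}
\end{remark*}

The next theorem concerns one fixed interaction of short range. Under the Palm measure of a stationary process we label the points $\dots<x_{-1}<x_0=0<x_1<\cdots$.

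\begin{thrm}\label{dense}
Let $\phi(t)=|t|^\b e^{-h(t)}$ with $h\in C^2(\R)$ even, and suppose that $|U(t)|+|U''(t)|\le C|t|^{-\kappa}$ for $|t|\ge1$ and some $\kappa>1$. Let $X_N$ be any stationary Gibbs processes for $\phi$ with finite intensities $\lambda_N\to\infty$.
\begin{enumerate}
\item[(a)] The Palm law of the ratios $(x_j/x_1)_{j\in\Z}$ converges to that of $\Sine_\b$.
\item[(b)] If $U\ge0$, $\widehat U>0$ and the $X_N$ are grand canonical Gibbs processes, then $\{\lambda_Nx:x\in X_N\}\to\Sine_\b$.
\end{enumerate}
\end{thrm}

Part (b) applies to $\phi(t)=(t^2/(1+t^2))^{\b/2}$, the gas of Gaudin \cite{Gau}, which also arises in Yukawa's theory of level dynamics \cite{Yuk}. Gaudin solved it for $\b=2$. For other $\b$ no exact solution seems to be known, cf.\ \cite{BGS}.

We can also say what happens when $\phi$ is a power only at large distances. Let $\A_\b$ be the class of interactions with $U(t)=-\b\log|t|+w(t)$, where $w\in C^2(\R\setminus\{0\})$ and, for some $\kappa>1$ and $b>0$,
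\[
|tw'(t)|+|t^2w''(t)|\le C(1+|t|)^{-\kappa},\qquad \lim_{t\to0}tU'(t)=-b .
\]
Any even Schwartz function $w$ is allowed, and the repulsion exponent $b$ may differ from $\b$.

\begin{thrm}\label{unique}
Let $\phi\in\A_\b$.
\begin{enumerate}
\item[(a)] For each $\rho>0$ there is exactly one law $\Pi_{\phi,\rho}$ of a Gibbs process for $\phi$ which almost surely has density $\rho$. It is stationary. For $\phi(t)=|t|^\b$ it is $\Sine_\b(\rho)$.
\item[(b)] Under \textup{(H1)--(H3)}, every limit point of $(X_N)$ is a mixture of the $\Pi_{\phi,\rho}$, $\rho\ge0$, where $\Pi_{\phi,0}$ is the empty process.
\end{enumerate}
\end{thrm}

By Theorem \ref{crit}(b), these limits are not random matrix processes unless $\phi$ is a power. They are nevertheless universal in the usual sense.

\begin{thrm}\label{fixed}
Let $\phi\in\A_\b$, let $Q\in C^2(\R)$ with $Q(t)/\log|t|\to\infty$ as $|t|\to\infty$, and let $h\in C^2(\R)$ be even with $h,h''$ bounded. Let $(t_1,\dots,t_N)$ have density proportional to
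\[
\prod_{i<j}\phi\big(N(t_i-t_j)\big)\exp\Big\{-N\sum_jQ(t_j)-\sum_{i<j}h(t_i-t_j)\Big\}.
\]
Suppose that
\[
\mathcal I(\nu)=\int Q\,d\nu+\frac12\iint\big(h(s-t)-\b\log|s-t|\big)\,d\nu(s)d\nu(t)
\]
has a unique minimizer $\mu$ among probability measures, and that $\mu$ has a continuous positive density near $a$. Then $\{N(t_j-a)\}\to\Pi_{\phi,\mu(a)}$, and all correlation measures converge vaguely.
\end{thrm}

We compare these results with earlier work. For $\phi(t)=|t|^\b$, Theorem \ref{fixed} removes analyticity, convexity and the average over $a$ from the local theorem of \cite{Ven}. For the same interaction, the equations \eqref{DLR} for $\Sine_\b$ were proved in \cite{DHLM}, and uniqueness of the free energy minimizer in \cite{EHL}. Assiotis \cite{Ass} proved uniqueness among stationary solutions of finite renormalized energy. Chabredier and Lebl\'e \cite{CL} proved it among solutions with number variance $O(\log^2 L)$ and, using the local laws of \cite{Pei}, deduced convergence of $\b$-ensembles. These uniqueness proofs use the convexity of $-\log$ on the half-line, which fails in $\A_\b$. Bourgade and Huang \cite{BH} characterize $\Sine_\b$ for rational $\b$ by its loop equations, using an integrable structure specific to the logarithm. To our knowledge, Theorems \ref{crit} and \ref{dense} are new, and so are Theorems \ref{unique} and \ref{fixed} for non-convex $U$. We obtain no rates of convergence, and hard cores are not covered.

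Section 2 introduces the finite ensembles that arise by conditioning on the outside of a large interval, and describes their limits. Section 3 proves uniqueness of the Gibbs process. The remaining statements are deduced in Section 4.

\section{The associated local ensembles}

In this section and the next, $\phi\in\A_\b$. Multiplying $\phi$ by a constant, we assume $w(\pm\infty)=0$. Then $w\in L^1$, $\phi$ is locally absolutely continuous with $\phi(0)=0$, and for all $t$ and $R\ge1$,
\begin{align}\label{facts}
\begin{gathered}
|U''(t)|\le Ct^{-2},\qquad U(t)\ge-\b\log_+|t|-C,\\
\frac1{2R}\int_{-R}^RU(t+\tau)\,d\tau\le-\b\log R+C .
\end{gathered}
\end{align}

For $L,D\ge4$ let $\G(L,D)$ be the set of laws of $n\le DL$ particles in $[-DL,DL]$ (we allow $n=0$) with density proportional to $e^{-H}$, where
\[
H=\sum_{i<j}(U+h)(x_i-x_j)+\sum_jV(x_j).
\]
Here $h\in C^2$ is even with $|h''|\le D/L^2$, and $V$ is $C^2$ on $[-3L,3L]$ with $|V''|\le D/L$ there. Elsewhere $V$ takes values in $(-\infty,\infty]$ and we only require $e^{-V}\in L^1$. Put $n_c=X([c,c+1))$ for $c\in\Z$, and
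\begin{gather*}
\theta(x)=\frac1\b\Big(V'(x)+\sum_jh'(x-x_j)\Big),\\
m(z)=\sum_j\frac1{x_j-z},\qquad s(z)=m(z)+\theta(0).
\end{gather*}
We write $z=E+\ii\eta$, and $f[x,x']$ for the divided difference of $f$, with $f[x,x]=f'(x)$. Bounds on the $L^p$ norm $\|\cdot\|_p$ of a random variable hold for every $p<\infty$, with constants depending on $p$, $\phi$ and $D$.

\begin{prop}\label{law}
There is $D_1=D_1(\phi,D)$ such that every law in $\G(L,D)$ has the following properties.
\begin{enumerate}
\item[(i)] $\|n_c\|_p\le C$ for $|c|\le L$.
\item[(ii)] If $|V'(0)|>D_1$, then $\P(X([-2L,2L])\neq0)\le Ce^{-L}$.
\item[(iii)] If $|V'(0)|\le D_1$, there is a real random variable $q$ with $|q|\le C$ and
\[
\|s(z)^2+q\|_p\le C\big(\eta^{-1}+\sqrt{|z|/L}\big)\qquad(\eta\ge1,\ |z|\le L/4).
\]
\end{enumerate}
\end{prop}

The proof uses high moments of a loop equation, as in \cite{BMP}. For non-convex $U$ that equation does not close, because particles may cluster. We control the clusters by averaging over the position of one particle, in the spirit of \cite{Tho}.

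\begin{proof}
We may assume that $L$ is large. Let $\Phi(x)=V(x)+\sum_{j\ne i}(U+h)(x-x_j)$ be the potential felt by particle $i$.

\emph{Step 1: a large force.} Suppose $V'(0)>D_1$; the other sign is symmetric. By \eqref{facts}, for $|x|\le2L$ the value $\Phi(x)$ exceeds the mean of $\Phi$ over $[-3L,-5L/2]$ by at least $(D_1/2-C)L$. Jensen's inequality gives $\P(|x_i|\le2L)\le8e^{-(D_1/2-C)L}$. For large $D_1$ this proves (ii), and (i) in this case. From now on $|V'(0)|\le D_1$, so that $|\theta|\le C$ and $|\theta'|\le C/L$ on $[-3L,3L]$.

\emph{Step 2: clusters.} Let $3\le R\le\sqrt L$ be an integer, $|c|\le3L/2$ and $\nu_c=R\Im m(c+\ii R)$. Constants below do not depend on $R$. By \eqref{facts},
\[
U(t)-\frac1{2R}\int_{-R}^RU(t+\tau)\,d\tau\ge\b\log R\cdot1_{\{|t|\le1\}}-\frac{CR^2}{R^2+t^2}.
\]
The corresponding differences for $V$ and $h$ contribute $O(R^2/L)$ in total. So for $x_i=x\in[c,c+1)$, Jensen's inequality yields
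\[
e^{-\Phi(x)}e^{\b(n_c-1)\log R-C\nu_c}\le\int_{c-R}^{c+R+1}e^{-\Phi}.
\]
Let $k=X([c-R,c+R+1])$. This number does not change while $x_i$ moves in that interval. Divide by $k$, integrate over all variables and sum over $i$. Since $k\le5\nu_c$, we get
\[
\E\big[1_{\{n_c\ge1\}}e^{\b(n_c-1)\log R-C\nu_c}\big]\le1 .
\]
Hence $n_c\le C\nu_c/\log R+Y_c$ with $Y_c\ge0$ and $\|Y_c\|_p\le C$. It follows that
\begin{align}\label{cluster}
n_c^2\le\frac C{\log R}\,n_c\nu_c+Y_c^2 .
\end{align}

\emph{Step 3: the loop equation.} Let $\ell\in\{L,L/4\}$, $|E|\le3\ell/2$ and $1\le\eta\le L$. Let $\chi$ be a smooth cutoff at scale $\ell$, equal to $1$ on $[-2\ell,2\ell]$ and supported in $(-3\ell,3\ell)$. Put
\[
f(x)=\frac{\chi(x)}{x-z},\qquad\tilde f(x)=\frac{1-\chi(x)}{x-z}.
\]
Then $|\tilde f^{(k)}|\le CL^{-1-k}$ and $f[x,x']=-(x-z)^{-1}(x'-z)^{-1}-\tilde f[x,x']$. Symmetrizing the pair terms gives
\[
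\sum_j\big(f(x_j)\partial_jH-f'(x_j)\big)=\frac\b2P+T,\qquad P=\big(m(z)+\theta(E)\big)^2+q(z),
\]
where
\begin{align*}
q(z)&=2\sum_j\frac{\chi(x_j)\theta(x_j)-\theta(E)}{x_j-z}-\theta(E)^2+\sum_{i,j}\tilde f[x_i,x_j],\\
T&=\Big(\frac\b2-1\Big)\sum_jf'(x_j)+\sum_{i<j}(x_i-x_j)w'(x_i-x_j)f[x_i,x_j].
\end{align*}
As $\chi\theta$ has Lipschitz constant $C/L$ and $n\le DL$, we have $|q(z)|\le C$. As $\kappa>1$, Young's inequality gives
\begin{align}\label{T}
|T|\le C\sum_{c,c'}\frac{n_cn_{c'}(1+|c-c'|)^{-\kappa}}{|c-z||c'-z|}\le C\sum_c\frac{n_c^2}{|c-z|^2}.
\end{align}
For $x_k\in\operatorname{supp}\chi$ we have $|\partial_k\theta(E)|\le CL^{-2}$ and
\[
|\partial_kq(z)|\le\frac C{L|x_k-z|}+\frac C{L^2}\sum_j\frac1{|x_j-z|}.
\]
We use $|x_k-z|\le CL$, the Cauchy--Schwarz inequality and $\sum_j|x_j-z|^{-2}=\Im m(z)/\eta$ to obtain
\[
\sum_k|f(x_k)||\partial_kP|\le C\big(1+|m(z)+\theta(E)|\big)\frac{\Im m(z)}{\eta^2}\le\frac{C(1+|P|)}{\eta^2}.
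\]
Integration by parts gives $\E[(\frac\b2P+T)F]=\E\sum_kf(x_k)\partial_kF$. Take $F=\bar P|P|^{p-2}$ with $p$ even. By H\"older's inequality, $\|P\|_p^2\le C\|T\|_p\|P\|_p+C\eta^{-2}(1+\|P\|_p)$. Therefore
\begin{align}\label{loop}
\|P\|_p\le C\|T\|_p+C/\eta .
\end{align}

\emph{Step 4: proof of \textup{(i)}.} Take $\ell=L$ and $\eta=R$. Put $\delta(E)=3/2-|E|/L$ and
\[
M=\sup_{|E|<3L/2}\delta(E)\,\|\Im m(E+\ii R)\|_{2p}<\infty .
\]
Fix $E$ and let $\delta=\delta(E)$. The cells with $|c-E|>\delta L/2$ contribute at most $Cn^2/(\delta L)^2\le C\delta^{-2}$ to \eqref{T}. The other cells have $\delta(c)\ge\delta/2$. Group them into blocks of $R$ consecutive cells. Within a block the $\nu_c$ are comparable, and each is at least a constant times the number of particles in the block. By \eqref{cluster}, the sum of $n_c^2$ over a block has $L^p$ norm at most $CR^2M^2/(\delta^2\log R)+CR$. The maxima of $|c-z|^{-2}$ over the blocks sum to at most $C/R^2$. Thus
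\[
\|T\|_p\le C\delta^{-2}(1+M^2/\log R).
\]
Since $(\Im m)^2\le|P|+C$, \eqref{loop} gives $M^2\le C+CM^2/\log R$. For a large fixed $R$ we get $M\le C$, and (i) follows from $n_c\le2\nu_c$.

\emph{Step 5: proof of \textup{(iii)}.} Take $\ell=L/4$. Pairs with a point outside $[-L,L]$ contribute at most $CL^{-\kappa}\sum_j|f(x_j)|\le C/\eta$ to $T$. For the other terms we use \eqref{T} and (i). Hence $\|T\|_p\le C/\eta$, and so $\|P\|_p\le C/\eta$. Let $q=q(0)$, which is real and bounded. We have $|\theta(E)-\theta(0)|\le C|z|/L$ and
\[
|q(z)-q|\le\frac{C|z|}L+\frac CL\sum_j\min\Big(1,\frac{|z|}{|x_j|}\Big).
\]
By (i) the right side has $L^p$ norm at most $C\sqrt{|z|/L}$. This proves (iii).
\end{proof}

\begin{prop}\label{limit}
Fix $D$, and let the law of $X_k$ be a mixture of laws in $\G(L_k,D)$, where $L_k\to\infty$. Then $(X_k)$ is tight. Let $X$ be a limit point.
\begin{enumerate}
\item[(i)] $X$ has a density $\rho$, possibly random. Given $\rho$, it is empty if $\rho=0$ and is a stationary Gibbs process for $\phi$ if $\rho>0$.
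\item[(ii)] If $\rho$ is a positive constant, then $s(z)=\lim_B\sum_{|x_j|\le B}(x_j-z)^{-1}$ exists and
\begin{align}\label{inflaw}
\|n_c\|_p\le C,\qquad\|s(z)-\ii\pi\rho\|_p\le C/\eta\quad(\eta\ge1).
\end{align}
\item[(iii)] Suppose that $L_k^{-1}\sum_{x\in X_k}\delta_{x/L_k}$ converges vaguely in probability, in a neighborhood of $0$, to a deterministic measure with continuous positive density $\mu$. Then $\rho=\mu(0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{law}(i) gives tightness, the first bound in \eqref{inflaw}, and the uniform bound $\E\sum_{|x_j|>B}x_j^{-2}\le C/B$. The part of the mixture with $|V'(0)|>D_1$ converges to the empty process, and in the situations (ii) and (iii) its weight tends to zero. So we may assume $|V'(0)|\le D_1$.

Along a subsequence, $X_k$, $q$ and $s(\ii)$ converge jointly in law. By the tail bound, so does $s(z)=s(\ii)+\sum_j((x_j-z)^{-1}-(x_j-\ii)^{-1})$. We keep the letters $q,s$ for the limits. They satisfy
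\begin{align}\label{sq}
\|s(z)^2+q\|_p\le C/\eta\qquad(\eta\ge1).
\end{align}

\emph{Stationarity.} We use the method of \cite{FP}, which was applied to the pure log-gas in \cite{CL}. Fix $t\in\R$, take $K$ large, and put
\[
\psi(x)=\min\big\{1,\big(2-\log(1+|x|)/\log K\big)_+\big\}.
\]
Consider a law in $\G(L,D)$ with $L\ge 2K^2$, and its two images under $x\mapsto x^\pm=x\pm t\psi(x)$. The sum of their entropies relative to the original law is
\begin{multline*}
\E\Big[H(x^+)+H(x^-)-2H(x)-\sum_j\log\big(1-t^2\psi'(x_j)^2\big)\Big]\\
\le Ct^2\,\E\sum_{i,j}\psi[x_i,x_j]^2+\frac{C_{K,t}}L .
\end{multline*}
For $|x|\le|x'|$, the quotient $\psi[x,x']$ vanishes if $|x|>K^2$, and its modulus is at most $C(\log K)^{-1}(1+|x|)^{-1/4}(1+|x'|)^{-3/4}$. By Proposition \ref{law}(i) and $n\le DL$, the right side is at most $Ct^2/\log K+C_{K,t}/L$. We apply Pinsker's inequality and let $L\to\infty$, then $K\to\infty$. This shows that $X+t$ and $X$ have the same law.

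By the ergodic theorem $X$ has a density $\rho$, and it is empty on $\{\rho=0\}$. Moreover $\Im s(\ii B)\to\pi\rho$. By \eqref{sq}, $s(\ii B)^2\to-q$ almost surely along powers of two. Hence $\pi\rho=\sqrt{q_+}$, and on $\{\rho>0\}$ we have $\Re s(\ii B)\to0$ along this sequence.

\emph{The Gibbs property.} Let $\zeta(t)=t/(1+t^2)-1_{\{|t|>1\}}/t$ and
\[
\Theta_B=\Re s(\ii B)-B^{-1}\sum_j\zeta(x_j/B).
\]
Before the limit is taken, $\Theta_B=\theta(0)+\sum_{|x_j|>B}1/x_j$. In the limit, $\Theta_B\to0$ on $\{\rho>0\}$ along powers of two, because $\zeta$ is odd and $X$ has a density. Further, $\Theta_B-\Theta_{B'}=\sum_{B<|x_j|\le B'}1/x_j$ tends to zero uniformly in $B'\in[B,2B]$. So $\Theta_B\to0$ without restriction on $B$. It follows that on $\{\rho>0\}$ the product in \eqref{DLR} converges and $s$ is the principal value sum in (ii). Since $|s-\ii\pi\rho|\le|s^2+\pi^2\rho^2|/(\pi\rho)$, (ii) follows from \eqref{sq}.

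Fix $J=[-A,A]$ and $B>2A$. Let $\gamma^B$ be the kernel which resamples the points in $J$ according to \eqref{DLR}, with $Q=0$ and the product stopped at $B$. For $x\in J$ and $|y|>B$ we have $U'(x-y)=\b/y+O_A(y^{-2})$. So the true conditional law of $X_k$ in $J$ differs from $\gamma^B$ in total variation by at most
\[
\min\Big\{1,\ C_AX_k(J)\Big(|\Theta_B|+\sum_{|x_j|>B}x_j^{-2}+L_k^{-1}\Big)\Big\}.
\]
For bounded continuous $F$, the function $\gamma^BF$ is continuous at configurations with no point at $\pm A,\pm B$. Letting $k\to\infty$ and then $B\to\infty$ gives $\E F(X)=\lim_B\E\gamma^BF(X)$, which is \eqref{DLR}. Neither resampling nor translation changes $\rho$, so both properties hold conditionally on $\rho$. This proves (i).

\emph{The value of $\rho$.} If $\Im s\ge0$ and $q$ is real, then $|\Im s-\sqrt{q_+}|\le|s^2+q|^{1/2}$. By Proposition \ref{law}(iii), for $X_k$ and small $\delta>0$,
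\[
\|\Im s(\ii\delta L_k)-\sqrt{q_+}\|_2\le C\delta^{1/4}+o(1).
\]
Under the assumption of (iii), $\Im s(\ii\delta L_k)\to\pi\mu(0)$ in probability as $k\to\infty$ and then $\delta\to0$. Hence $\rho=\mu(0)$.
\end{proof}

\section{Proof of uniqueness in Theorem \ref{unique}}

Let $X$ be a Gibbs process for $\phi\in\A_\b$ with density $\rho>0$. The class $\A_\b$ is invariant under dilations, so we take $\rho=1$. Condition on the outside of $[-4L,4L]$ and on the number of points inside. The resulting field satisfies $|V''|\le C\sum_{|x_j|>4L}x_j^{-2}$ on $[-3L,3L]$. So, for a fixed $D$ and with probability tending to one, the conditional law lies in $\G(L,D)$. By Proposition \ref{limit}, $X$ is stationary and satisfies \eqref{inflaw}.

Under the Palm measure put $g_j=x_{j+1}-x_j$ and $u_j=x_j-j$. The gap sequence $(g_j)$ is stationary, and its law determines that of $X$. We will prove the following.

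\begin{prop}\label{ergodic}
The sequence $(g_j)$ is ergodic.
\end{prop}

This implies uniqueness. Indeed, the average of two different Gibbs laws of density one would be a Gibbs law of density one whose gap sequence is not ergodic.

\begin{remark*}[On the method]
We use an energy--entropy argument of the type studied by Thouless \cite{Thou} and Simon and Sokal \cite{SS}. If there were two phases, we could exchange $m$ consecutive particles between a sample of each. The freedom in placing the resulting interface gives entropy $\log m$. The difficulty is that the displacements $u_j$ interact with inverse square decay, so the energy of a plain exchange is also of order $\log m$. We correct the exchange by the half-harmonic extension of the difference of the two boundary conditions. This removes the quadratic part of the energy, and the remainder is $o(\log m)$ by the ergodic theorem. The sign of $U''$ plays no role.
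\end{remark*}

In the rest of this section, probabilities and norms refer to the Palm measure. By Campbell's formula, the points in $(0,A)$, given their number and all other points, still have the Gibbs density. Conditioning further on $x_{m+1}<A$ and letting $A\to\infty$, we get the same for $(x_1,\dots,x_m)$ given all other $x_j$. Since $x_j/j\to1$, the principal values may be taken symmetrically in the label $j$.

We extend sequences to step functions by $u(t)=u_j$ for $|t-j|<1/2$, and write $\langle u\rangle_J$ for the mean over an interval $J$.

\begin{lemma}\label{palm}
\begin{enumerate}
\item[(a)] $\|u_j-u_i\|_p\le C\log(2+|j-i|)$.
\item[(b)] $\|\langle u\rangle_J-\langle u\rangle_{J'}\|_p\le C\log\big(2\operatorname{diam}(J\cup J')/\min(|J|,|J'|)\big)$.
\item[(c)] $\|u_m\|_p=o(\log m)$ as $m\to\infty$.
\item[(d)] $\E g_0^{-1-a}<\infty$ for $a=\min(b/4,1)$.
\end{enumerate}
\end{lemma}

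\begin{proof}
(a) First consider the stationary law. Let $J=[0,\ell]$ and let $\omega_J$ be the Poisson integral of $1_J$ at height one. Then
\[
\sum_j\omega_J(x_j)-\ell=\frac1\pi\Im\int_{\ii}^{\ell+\ii}(s(z)-\ii\pi)\,dz .
\]
Deform the path to three sides of a square. By \eqref{inflaw}, the $L^p$ norm is at most $C\log(2+\ell)$. At distance $r$ from $\partial J$ we have $|1_J-\omega_J|\le C\min((1+r)^{-1},\ell r^{-2})$. So $\|X(J)-\ell\|_p\le C\log(2+\ell)$.

The Palm expectation of a function $F\ge0$ is at most the stationary expectation of $n_0\sup_{0\le t\le1}F(X-t)$. By the Cauchy--Schwarz inequality, the bound on $X(J)-\ell$ therefore holds under the Palm measure too. So does the second bound in \eqref{inflaw} for $\eta\ge4$, where the supremum is controlled by Cauchy's formula. Markov's inequality now gives $\P(|u_n|>t)\le C_p(\log(2+n+t)/t)^p$ for all $p$. Together with stationarity of the gaps, this implies (a).

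(b) Let $F(z)=\int u(t)(t-z)^{-2}dt$. We claim that $\|F(z)\|_p\le C/\eta$ for all $\eta>0$. Adding a constant to $u$ does not change $F$, so we may assume $|E|\le1$. For $\eta\le4$ the claim follows from (a). For $\eta\ge4$ put $\tilde u(t)=x(t)-t$, so that $|\tilde u-u|\le1/2$. Then
\[
s(z)-\ii\pi=-\int\frac{\tilde u(t)\,dt}{(t-z)^2}+\int\frac{\tilde u(t)^2\,dt}{(t-z)^2(x(t)-z)} .
\]
The claim follows from (a), \eqref{inflaw} and $|x(t)-z|\ge\eta$.

Thus the harmonic extension $\mathsf u$ of $u$ to the upper half-plane satisfies $\|\nabla\mathsf u\|_p\le C/\eta$. Let $\ell=|J|$ and $k(\eta)=\langle\mathsf u(\cdot+\ii\eta)\rangle_J$. Harmonicity gives $\|k''(\eta)\|_p\le C/(\ell\eta)$. From
\[
k(0)=k(\ell)-\ell k'(\ell)+\int_0^\ell\eta k''(\eta)\,d\eta
\]
we get $\|\langle u\rangle_J-\mathsf u(E+\ii\ell)\|_p\le C$ for $E\in J$. Join the points so associated with $J$ and $J'$ by a path through height $\operatorname{diam}(J\cup J')$. Integrating the gradient along it proves (b).

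(c) Let $S$ be the spectral measure of $(g_j-1)$. By (b), the variable $n^{-1}\sum_{j=0}^{n-1}(u_{j+n}-u_j)$ is bounded in $L^2$. This implies $S([-1/n,1/n])\le Cn^{-2}$. Hence
\[
\E u_m^2\le C\int\min(m^2,k^{-2})\,S(dk)\le C\log m .
\]
Interpolation with (a) gives (c).

(d) Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. Put $\xi=(x_1+\e)^{-1}$. In the conditional law of the ordered points in $(0,2)$, integrate by parts along the vector field $(\xi^a\chi(x_j))_{j\ge1}$. There are no boundary terms, since $\phi(0)=0$.

The divergence is $-a\xi^{1+a}\chi(x_1)+\xi^a\sum_{j\ge1}\chi'(x_j)$. In the force term we symmetrize the pairs of points in $(0,4]$. For pairs $-4\le x_k\le0<x_j<2$ we use $-U'(t)\ge b/(2t)-C$ on $(0,6]$. The force from the points outside $[-4,4]$, and the number $X([-4,4])$, are both at most $C|s(4\ii)|$. Since $a\xi\le b/(4x_1)$, we obtain
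\[
\frac b4\,\E\big[\chi(x_1)\xi^a/x_1\big]\le C\,\E\big[\xi^a|s(4\ii)|^2\big].
\]
So $\E\xi^{1+a}\le1+C\,\E[\xi^a|s(4\ii)|^2]$. By H\"older's inequality, $\E\xi^{1+a}$ stays bounded as $\e\to0$.
\end{proof}

Let $x,x'$ be independent samples of the Palm measure, and put $d=x'-x=u'-u$. Let $I=\{1,\dots,m\}$, let $\Lambda=(l,l')=(\frac12,m+\frac12)$, and let $r(t)=\operatorname{dist}(t,\partial\Lambda)$. Define $\Psi=d$ outside $\Lambda$, and for $t\in\Lambda$,
\[
\Psi(t)=\int_{\R\setminus\Lambda}\mathsf P(t,\tau)d(\tau)\,d\tau,\qquad
\mathsf P(t,\tau)=\frac1{\pi|t-\tau|}\sqrt{\frac{(t-l)(l'-t)}{(\tau-l)(\tau-l')}} .
\]
This is M.~Riesz's Poisson kernel for the half-Laplacian, see \cite[Ch.~I, \S6]{Lan}. It has integral one in $\tau$, and
\begin{align}\label{harm}
\int_0^\infty\frac{2\Psi(t)-\Psi(t+\tau)-\Psi(t-\tau)}{\tau^2}\,d\tau=0\qquad(t\in\Lambda).
\end{align}
Note that $\Psi$ depends only on the particles with labels outside $I$. For a sequence $\psi$ put $(\mathcal L\psi)_i=\sum_{j\ne i}(\psi_i-\psi_j)/(i-j)^2$.

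\begin{lemma}\label{ext}
Uniformly in $m$, for $t\in\Lambda$, $k=1,2$, $t_1,t_2\in\R$ and $i\in I$,
\begin{align}
\|\Psi^{(k)}(t)\|_p&\le Cr(t)^{-k},&\|\Psi(t)-d(t)\|_p&\le C\log(2+r(t)),\label{ext1}\\
\|(\mathcal L\Psi)_i\|_p&\le Cr(i)^{-3/2},&\|\Psi(t_1)-\Psi(t_2)\|_p&\le C\log(2+|t_1-t_2|).\label{ext2}
\end{align}
\end{lemma}

\begin{proof}
By symmetry let $r=r(t)=t-l$, and write $\sigma=r(\tau)$. For $k=0,1,2$,
\[
|\partial_t^k\mathsf P|+\sigma|\partial_\tau\partial_t^k\mathsf P|\le Cr^{-k}\mathsf P .
\]
Also $\mathsf P\le\sqrt{r/\sigma}/(r+\sigma)$ for $\tau<l$, and $\mathsf P\le\sqrt{r/\sigma}/(m+\sigma)$ for $\tau>l'$. Subtract the constant $c=\langle d\rangle_{[l-r,l]}$ from $d$ and integrate by parts on each half-line. The primitive of $d-c$ is $\sigma$ times its mean over the interval of length $\sigma$ adjacent to $\Lambda$. By Lemma \ref{palm}(b), $r^k\|(\Psi-c)^{(k)}(t)\|_p$ is at most a constant times
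\[
\int_0^\infty\frac{\sqrt{r/\sigma}}{r+\sigma}\Big(1+\Big|\log\frac\sigma r\Big|\Big)d\sigma+\int_0^\infty\frac{\sqrt{r/\sigma}}{m+\sigma}\Big(1+\log\frac mr+\Big|\log\frac\sigma m\Big|\Big)d\sigma ,
\]
which is bounded. Together with Lemma \ref{palm}(a), this proves \eqref{ext1}.

The second bound in \eqref{ext2} follows from the bound on $\Psi'$ if one of the points, say $t_1$, lies in $\Lambda$ and $|t_1-t_2|\le r(t_1)/2$. Otherwise it follows from the bound on $\Psi-d$ and Lemma \ref{palm}(a).

For the first bound we may now assume that $r=r(i)$ is large. Put $G(\tau)=2\Psi(i)-\Psi(i+\tau)-\Psi(i-\tau)$. We compare $(\mathcal L\Psi)_i=\sum_{n\ge1}G(n)/n^2$ with the vanishing integral \eqref{harm}. We have $\|G(\tau)\|_p\le C\tau^2/r^2$ for $\tau\le r/2$, and $\|G(\tau)\|_p\le C\log(2+\tau)$ always. So the range $\tau\le\sqrt r+1$ contributes $O(r^{-3/2})$ to both expressions.

For $n>\sqrt r$ and $|\tau-n|<1/2$, replacing $\tau^{-2}$ by $n^{-2}$ costs $O(r^{-2}\log r)$ in total. On the unit cell around an integer $j$, $\Psi$ is constant if $j\notin I$, and differs from $\Psi(j)$ by $O(1/r(j))$ in $L^p$ if $j\in I$. Replacing $G(\tau)$ by $G(n)$ therefore costs at most
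\[
C\sum_{j\in I,\ |j-i|>\sqrt r}\frac1{r(j)(j-i)^2}\le Cr^{-3/2}.\qedhere
\]
\end{proof}

We now define the exchange. Let $K\ge2$ be an integer and $m\ge4K$. Let $\psi_j=\Psi(j)$, except that on $\{0,\dots,K\}$ and $\{m+1-K,\dots,m+1\}$ we interpolate linearly between the end values. Put
\[
y=x+\psi,\qquad y'=x'-\psi .
\]
Outside $I$ we have $y=x'$ and $y'=x$. For $\e>0$ let
\[
\Omega_m=\big\{|\psi_{i+1}-\psi_i|\le\min(\e,g_i/2,g_i'/2)\text{ for }0\le i\le m\big\}.
\]
On $\Omega_m$ both $y$ and $y'$ are increasing. By Lemma \ref{ext}, for $0\le i\le m$,
\[
\|\psi_{i+1}-\psi_i\|_p\le C\,\frac{\log(K+r(i))}{K+r(i)},
\]
with $C$ independent of $K$. Let $\alpha=1+a/2$. The inequalities of Markov and H\"older and Lemma \ref{palm}(d) give
\begin{align}\label{Omega}
\sup_m\P(\Omega_m^c)\le C_\e\sum_{k\ge K}\Big(\frac{\log k}k\Big)^\alpha\longrightarrow0\qquad(K\to\infty).
\end{align}

Write $x_{ij}=x_j-x_i$, and similarly for other sequences. The energy of the exchange is
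\[
\Delta=\sum_{i<j}\big[U(y_{ij})+U(y_{ij}')-U(x_{ij})-U(x_{ij}')\big],
\]
to which only pairs meeting $I$ contribute. Given the particles outside $I$, the map $(x_I,x_I')\mapsto(y_I',y_I)$ is a transposition followed by a translation. It preserves Lebesgue measure and multiplies the conditional density by $e^{-\Delta}$. Hence, for every measurable set $\mathcal E$ of sequences,
\begin{align}\label{change}
\P(x'\in\mathcal E)\ge\E\big[1_{\Omega_m}1_{\{y\in\mathcal E\}}e^{-\Delta}\big].
\end{align}
The key estimate is the following.

\begin{prop}\label{cost}
For fixed $K$ and $\e$, the series $\Delta$ converges absolutely almost surely on $\Omega_m$, and $\E[1_{\Omega_m}|\Delta|]=o(\log m)$.
\end{prop}

\begin{proof}
Constants may depend on $K$. The sequence $\psi-\Psi$ is bounded in $L^p$ and supported within distance $K$ of $\partial\Lambda$. So the bounds \eqref{ext2} hold for $\psi$. The sequence $e=d-\psi$ is supported in $I$, with $\|e_i\|_p\le C\log(2+r(i))$. For $n\ge1$ and $t>0$ put
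\[
W_n(t)=U(t)-U(n)-U'(n)(t-n)-\frac{\b(t-n)^2}{2n^2}.
\]
For $k=0,1,2$ we have
\begin{align}\label{W}
|W_n^{(k)}(t)|\le Cn^{-3}(1+|t-n|)^4\big(1+t^{-\max(k,1)}\big).
\end{align}
For $|t-n|\le n/2$ this follows from $W_n''(t)=\b t^{-2}-\b n^{-2}+w''(t)$. For $|t-n|>n/2$ it follows from $|tU'(t)|+|t^2U''(t)|\le C$.

With $n=j-i$, the term $(i,j)$ of $\Delta$ equals $R_{ij}-\b\psi_{ij}e_{ij}/n^2$, where
\[
R_{ij}=W_n(y_{ij})+W_n(y'_{ij})-W_n(x_{ij})-W_n(x'_{ij}).
\]

\emph{The quadratic part.} Its sum converges absolutely and equals $-\b\sum_{i\in I}e_i(\mathcal L\psi)_i$. By \eqref{ext2}, this is bounded in $L^1$.

\emph{Boundary pairs.} Call $(i,i+n)$ \emph{deep} if $K+2n\le i\le m-K-3n$. For each $n$, at most $Cn$ pairs meet $I$ and are not deep. The variable $Z=1+|u_{ij}|+|u'_{ij}|+|\psi_{ij}|$ satisfies $\|Z\|_p\le C\log(2+n)$. On $\Omega_m$, all four arguments of $W_n$ are at least $\min(g_i,g_i')/2$. By \eqref{W} and Lemma \ref{palm}(d),
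\[
\E[1_{\Omega_m}|R_{ij}|]\le C\gamma_n,\qquad\gamma_n:=n^{-3}\log^4(2+n).
\]
Since $\sum n\gamma_n<\infty$, these pairs contribute $O(1)$.

\emph{Deep pairs.} Here $r(i)\ge2n$, and \eqref{ext1} gives
\begin{align}\label{slow}
\|\psi_{i,i+n}\|_p\le\frac{Cn}{r(i)},\qquad\|\psi_{i+1,i+1+n}-\psi_{i,i+n}\|_p\le\frac{Cn}{r(i)^2}.
\end{align}
Let $\tau_i^n=W_n'(x_{i,i+n})-W_n'(x'_{i,i+n})$. This sequence is stationary in $i$, does not depend on $m$, and has $\|\tau_i^n\|_\alpha\le C\gamma_n$. On $\Omega_m$ we have $|\psi_{ij}|\le\min(x_{ij},x'_{ij})/2$. Since $\alpha\le2$, Taylor's formula and \eqref{W} give
\[
|R_{ij}-\psi_{ij}\tau_i^n|\le Cn^{-3}Z^4\big(\psi_{ij}^2+|\psi_{ij}|^\alpha\min(g_i,g_i')^{-\alpha}\big).
\]
The expectation of the right side is at most $C\gamma_n(n/r(i))^\alpha$. Its sum over all deep pairs is at most $C\sum n\gamma_n$.

It remains to treat $\sum_nS_n$, where $S_n=\sum_i\psi_{i,i+n}\tau_i^n$ runs over the deep pairs. By \eqref{slow}, $\E|S_n|\le Cn\gamma_n\log m$. By dominated convergence it suffices to show $\E|S_n|=o(\log m)$ for fixed $n$.

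Let $\bar\tau$ be the limit in $L^\alpha$ of the ergodic averages of $\tau_i^n$. The sum $\sum_i\psi_{i,i+n}$ telescopes to $nd_{m+1}$ plus a term bounded in every $L^p$. So $\E|\bar\tau\sum_i\psi_{i,i+n}|=o(\log m)$ by Lemma \ref{palm}(c). For the rest, split the range of $i$ into blocks of length $B$, and replace $\psi_{i,i+n}$ by its first value in each block. By \eqref{slow},
\[
\E\Big|\sum_i\psi_{i,i+n}(\tau_i^n-\bar\tau)\Big|\le C_{n,B}+C_n\log m\,\Big\|\frac1B\sum_{i=1}^B\tau_i^n-\bar\tau\Big\|_\alpha .
\]
The last norm tends to zero as $B\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ergodic}]
Suppose not. Then there is a bounded function $f(g_0,\dots,g_k)$, $1$-Lipschitz for the maximum norm, whose ergodic averages have a non-constant limit $\bar f$. After subtracting a constant, both $\{\bar f>3\e\}$ and $\{\bar f<-3\e\}$ have positive probability for some $\e>0$. Write $f_i(x)=f(g_i,\dots,g_{i+k})$. Forward and backward averages have the same limit. So for a large integer $M>2(k+1)\|f\|_\infty/\e$, the event
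\[
\mathcal B_m=\Big\{\sum_{i=m-\ell}^{m-1}f_i(x)>2\e\ell\ \text{ and }\sum_{i=m}^{m+\ell-1}f_i(x')<-2\e\ell\ \text{ for all }\ell\ge M\Big\}
\]
has probability $3p_0>0$, independent of $m$. By \eqref{Omega}, choose $K$ with $\P(\Omega_m^c)\le p_0$ for all $m\ge 4K$.

On $\Omega_m$, the gaps of $y$ with labels $0,\dots,m$ are within $\e$ of those of $x$. The later gaps equal those of $x'$. Hence on $\Omega_m\cap\mathcal B_m$ the sequence $y$ belongs to
\[
\mathcal E_m=\Big\{\sum_{i=m-\ell}^{m-1}f_i>0\text{ for }M\le\ell\le m,\quad\sum_{i=m}^{m+\ell-1}f_i<0\text{ for }\ell\ge M\Big\}.
\]
By Proposition \ref{cost}, $\P(\Omega_m,\ \Delta>\frac12\log m)\le p_0$ for large $m$. So \eqref{change} gives $\P(x'\in\mathcal E_m)\ge p_0m^{-1/2}$.

On the other hand, $\mathcal E_m$ and $\mathcal E_{m'}$ are disjoint if $m'\ge m+M$, because they prescribe opposite signs for $\sum_{i=m}^{m'-1}f_i$. Therefore $\sum_m\P(x'\in\mathcal E_m)\le M$, a contradiction.
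\end{proof}

\section{Proofs of Theorems \ref{crit}--\ref{fixed}}

\begin{proof}[Proof of Theorem \ref{fixed} and Theorem \ref{unique}\textup{(a)}]
Normalize $w(\pm\infty)=0$ and put
\[
k_N(t)=U(Nt)+\b\log N=-\b\log|t|+w(Nt).
\]
For every $M$ we have $k_N(t)\ge\min(-\b\log|t|,M)-o(1)$ uniformly in $t$. To see this, use \eqref{facts} for $|t|\le N^{-1/2}$ and the decay of $w$ otherwise. Also $\iint w(N(s-t))\,d\nu(s) d\nu(t)=O(1/N)$ if $\nu$ has a bounded density.

With these two facts the usual large deviation argument applies, see \cite[Section 2.6]{AGZ} or \cite{CGZ}. By the second fact and Jensen's inequality, the partition function with kernel $k_N$ is at least $\exp\{-N^2\min\mathcal I-o(N^2)\}$. By the first fact and truncation, a closed set $\mathcal C$ of empirical measures has weight at most $\exp\{-N^2\inf_{\mathcal C}\mathcal I+o(N^2)\}$. So the empirical measure tends to $\mu$ in probability.

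Put $x_j=N(t_j-a)$ and condition on the points outside $[-4N,4N]$. The other points have pair potential $U+h(\cdot/N)$ and field
\[
V(x)=NQ(a+x/N)+\sum_{|x_j|>4N}\big(U(x-x_j)+h((x-x_j)/N)\big).
\]
Their law lies in $\G(N,D)$ for a fixed $D$. By Proposition \ref{limit}, every limit point is a stationary Gibbs process of density $\mu(a)$. By Section 3 there is only one such law. The correlation measures converge by Proposition \ref{law}(i). This proves Theorem \ref{fixed}.

For $h=0$ and $Q(t)=ct^2$, the measure $\mu$ is a semicircle law, and $\mu(0)$ takes every positive value as $c$ varies. This gives the existence of $\Pi_{\phi,\rho}$. It also shows that $\rho\mapsto\Pi_{\phi,\rho}$ is measurable, as a pointwise limit of continuous maps. For $\phi(t)=|t|^\b$ this is the Gaussian $\b$-ensemble, whose limit is $\Sine_\b(\rho)$ by \cite{VV}.
\end{proof}

From now on we use Proposition \ref{limit}(i) in the following form: every limit point is a mixture of the $\Pi_{\phi,\rho}$.

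\begin{proof}[Proof of Theorem \ref{crit} and Theorem \ref{unique}\textup{(b)}]
Let $X_N\to X$ along a subsequence. By (H1), $X$ has intensity measure at most $C\,dx$. Fix $L\ge4$ and $J=[-4L,4L]$; almost surely $X$ has no point on $\partial J$. Write the weight in \eqref{DLR} as
\[
\omega_N(x)=c_Ne^{\vartheta_Nx}A_N(x),\qquad A_N(0)=A_N(1)=1 .
\]
Define $A_N^B$ in the same way, omitting $Q_N$ and the points outside $[-B,B]$. If $\Phi(0)=\Phi(1)$, then $\Phi'(x)=\int_0^1(\Phi'(x)-\Phi'(x'))\,dx'$. Applying this to each omitted factor and using (H1), we get
\[
\E\sup_J\Big|\log\frac{A_N}{A_N^B}\Big|\le C_L\sup_{0\le\tau\le1}\int_{B-4L}^\infty|U_N'(t+\tau)-U_N'(t)|\,dt+o(1).
\]
By (H2) and (H3), along a further subsequence $(X_N,A_N,\vartheta_N)$ converges in law to $(X,A,\vartheta)$, with $A\in C(J)$ and $\vartheta\in[-\infty,\infty]$. Here $A$ is the uniform limit in probability of the functions $A^B$ built from $\phi$ and $X\setminus J$. It is a function of $X\setminus J$ and is positive in the interior of $J$.

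The law on $J^n$ with density proportional to
\begin{align}\label{kernel}
\prod_{i<j}\phi(x_i-x_j)\prod_iA(x_i)e^{\vartheta x_i}
\end{align}
depends weakly continuously on $(\phi,A,\vartheta)$, where for $\vartheta=\pm\infty$ all particles sit at $\pm4L$. So \eqref{kernel} is the conditional law of $X$ in $J$, given $X\setminus J$, $X(J)=n$ and $\vartheta$. In particular, $\vartheta$ is finite unless $n=0$.

\emph{Sufficiency.} Let $\phi\in\A_\b$. On $[-3L,3L]$, the function $V(x)=-\log A(x)-\vartheta x$ satisfies
\[
|V''(x)|=\Big|\sum_{y\in X\setminus J}U''(x-y)\Big|\le C\sum_{y\in X\setminus J}y^{-2}.
\]
The right side has mean at most $C/L$, and $\E X(J)\le CL$. By Markov's inequality, the law of $X\cap J$ is within total variation distance $C/D$ of a mixture of laws in $\G(L,D)$. Let $L\to\infty$. By Proposition \ref{limit} and lower semicontinuity of this distance, the law of $X$ is within $C/D$ of a mixture of the $\Pi_{\phi,\rho}$. Since $\rho$ is a function of the configuration, the set of such mixtures is closed in total variation. Letting $D\to\infty$ proves Theorem \ref{unique}(b), and Theorem \ref{crit}(a) is a special case.

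\emph{Necessity.} Let $\phi$ be any interaction, and let $X$ be a mixture of the $\Sine_\b(\rho)$ which is not almost surely empty. Then $X$ is a Gibbs process for $|t|^\b$, and $\P(X(J)\ge2)>0$ for large $L$. Averaging \eqref{kernel} over $\vartheta$ replaces the exponential factor by $G(\sum x_i)$, with a Laplace transform $G$. It is finite almost everywhere, hence smooth and positive, on the relevant open interval. Comparing the two conditional densities gives, for some $n\ge2$ and $W(t)=U(t)+\b\log|t|$,
\[
\sum_{i<j}W(x_i-x_j)=\sum_iv(x_i)+\log G\Big(\sum_ix_i\Big),
\]
with $v$ continuous in the interior of $J$. So $W$ extends continuously to $0$, and the identity holds on the whole open cube. Applying $\partial_1\partial_2$ in the sense of distributions gives $-W''(x_1-x_2)=(\log G)''(\sum x_i)$. The two arguments vary independently, so $W''$ is constant.

As $L$ is arbitrary and $W$ is even, $W(t)=c_0+c_2t^2$. By (H2) and (H3), $U(B+2)-2U(B+1)+U(B)\to0$ as $B\to\infty$. Hence $c_2=0$.
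\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
We drop the index $N$ and write $\E^0$ for the Palm expectation. The classes $\G(L,D)$ below refer to the interaction $|t|^\b$.

(a) Let $F(X,x)$ be a bounded continuous function of finitely many of the ratios seen from the point $x\in X$, with Palm mean zero under $\Sine_\b$. It is invariant under dilations. Condition on $X\setminus[-4,4]$ and $X([-4,4])$, and put
\[
L=\Big\lceil\lambda+X([-4,4])+\sum_{y\in X,\ |y|>4}|y|^{-\kappa}\Big\rceil .
\]
Then $L\ge\lambda$ and $\E L\le C\lambda$. For every integer $0\le c<L$, the conditional law of $\{Lx-c:x\in X,\ |x|\le4\}$ lies in $\G(L/2,D)$, with $D$ depending only on $\phi$.

Consider the conditional expectation of $\sum_{x:\,Lx\in[c,c+1)}F(X,x)$. Its modulus is at most $\e(L)$, for a deterministic function $\e$ decreasing to zero. Indeed, take any sequence of such conditional laws with $L\to\infty$. Its limit points are mixtures of the $\Sine_\b(\rho)$, under which the sum is almost surely continuous and has mean zero. The sums are uniformly integrable by Proposition \ref{law}(i). Summing over $c$, we obtain
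\[
|\E^0F|=\lambda^{-1}\Big|\E\sum_{x\in X\cap[0,1)}F(X,x)\Big|\le\e(\lambda)\,\E L/\lambda\longrightarrow0 .
\]

(b) Let $\mathsf z$ be the activity and $\Phi=\sum_{x\in X}U(x)$. The Georgii--Nguyen--Zessin equation gives $\lambda=\mathsf z\,\E e^{-\Phi}$ and $\lambda\,\E^0\sum_{j\ne0}U(x_j)=\mathsf z\,\E[\Phi e^{-\Phi}]$. Since $\Phi$ and $e^{-\Phi}$ are negatively correlated, $\E^0\sum_{j\neq0}U(x_j)\le\E\Phi=\lambda\int U$. So the measure $\gamma_\lambda=\lambda^{-1}\E^0\sum_j\delta_{x_j}$ satisfies
\[
\int\min(U,M)\,d\gamma_\lambda\le\int U\,dt+M/\lambda\qquad\text{for all }M>0.
\]
As $U\ge0$, and $U\ge1$ near $0$, this bounds $\lambda^{-2}\E X([0,\delta])^2$ for a small $\delta$. By stationarity and the Cauchy--Schwarz inequality, $\gamma_\lambda([t,t+1])\le C$ for all $t$.

Let $\gamma$ be a vague limit point of the $\gamma_\lambda$. Then $\int U\,d\gamma\le\int U\,dt$. The measure $\gamma-dt$ is the limit of the covariance measures of $\lambda^{-1}\sum_{x\in X}\delta_x$, so it has a nonnegative spectral measure $S$. Mollify $U$ and multiply by a wide Gaussian. These approximations are dominated by $C(\log_+(1/|t|)+(1+|t|)^{-\kappa})$, which is $\gamma$-integrable. Parseval's formula and Fatou's lemma then give
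\[
\int\widehat U\,dS\le\int U\,d(\gamma-dt)\le0 .
\]
Since $\widehat U>0$, we get $S=0$. Thus $\lambda^{-1}\sum_{x\in X}\delta_x$ tends vaguely to Lebesgue measure in probability. As $\kappa>1$, also $\lambda^{-1}\sum_{|y|>4}|y|^{-\kappa}$ converges in probability to a constant.

Therefore, for a fixed $D$ and with probability tending to one, the conditional law of $\{\lambda x:x\in X,\ |x|\le4\}$ lies in $\G(\lambda,D)$. Proposition \ref{limit}(iii) gives $\rho=1$, so the limit is $\Sine_\b$.
\end{proof}

\end{document}
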